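\documentclass[letterpaper,10pt]{amsart}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\THH}{THH}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
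\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Rigidity of the $K(n)$-local category]{Rigidity of the $K(n)$-local category when $p-1$ divides $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A triangulated category is rigid if it is the homotopy category of only one stable homotopy theory. We prove that the $K(n)$-local category is rigid whenever $p-1$ divides $n$, and that the $E(n)$-local category is rigid whenever $n\geq p-1$. In particular, both are rigid at every height at $p=2$. These results extend the height one theorems of Roitzheim and Ishak. Our main tool is the action of the ring $\pi_*F(E_n,E_n)$ on the coefficients of Morava $E$-theory.
\end{abstract}

\maketitle
\tableofcontents

An \emph{enhancement} of a triangulated category $\cT$ is a presentable stable $\infty$-category $\cC$ together with an exact equivalence
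\[
\Phi\colon \cT\longrightarrow h\cC .
\]
We call $\cT$ \emph{rigid} if any two enhancements have equivalent underlying $\infty$-categories. Schwede proved that the stable homotopy category is rigid \cite{Sch01,Sch07}. In chromatic homotopy theory one fixes a prime $p$ and asks the same question about the homotopy categories of $\Sp_{K(n)}$ and $\Sp_{E(n)}$, the $K(n)$-local and $E(n)$-local spectra.

When $p$ is large compared to $n^2$, the $E(n)$-local category is not rigid, because it has an algebraic enhancement \cite{Franke,Pat,Pst,PP}. At small primes these categories behave very differently from their algebraic approximations, and Spanier--Whitehead duality gives a good example. Strickland \cite{Str} showed that the $K(2)$-local dual of Morava $E$-theory has $\pi_*DE_2\cong\pi_*\Sigma^{-4}E_2$, equivariantly for the Morava stabilizer group. Yet for finite subgroups $F$ at $p=2$, Bobkova \cite{Bob} proved that
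\[
DE_2^{hF}\simeq \Sigma^{44}E_2^{hF},
\]
following a similar result of Behrens \cite{Beh} at $p=3$; see also \cite{BGHS}. Such statements involve function spectra and coherent group actions, which are not part of the data of a triangulated category. Rigidity says that the triangulation determines this structure all the same.

At $n=1$ and $p=2$, rigidity was proved by Roitzheim \cite{Roi} for the $E(1)$-local category and by Ishak \cite{Ish} for the $K(1)$-local category. Both proofs work with explicit generators and relations for $v_1$-periodic homotopy groups. To our knowledge no case with $n\geq 2$ was known. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and $n\geq 1$.
\begin{enumerate}
\item If $p-1$ divides $n$, then $h\Sp_{K(n)}$ is rigid.
\item If $n\geq p-1$, then $h\Sp_{E(n)}$ is rigid.
\end{enumerate}
In particular, at $p=2$ both categories are rigid for every $n$.
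\end{theorem}

We deduce this from a criterion which holds at all primes and heights. Write $\one$ for the local sphere. An enhancement $\cC$ determines an action of the stable stems on $\one$, so the first $p$-torsion class $\alpha_1$ (which is $\eta$ at $p=2$) gives an element $\alpha^{\cC}\in\pi_{2p-3}\one$. If $\iota\colon\one\to E_k$ is the unit of Morava $E$-theory, then the Toda bracket $\langle\iota,\alpha^{\cC},p\rangle$ is a multiple of $v_1$ modulo $p$.

\begin{theorem}\label{thm:criterion}
Let $\cC$ be an enhancement of $h\Sp_{K(n)}$, respectively of $h\Sp_{E(n)}$, at any prime. Assume that $\langle\iota,\alpha^{\cC},p\rangle$ is non-zero in $(E_k)_{2p-2}/p$ for $k=n$, respectively for all $1\leq k\leq n$. Then the mapping spectrum functor $\map_{\cC}(\Phi\one,-)$ is an equivalence from $\cC$ to $\Sp_{K(n)}$, respectively to $\Sp_{E(n)}$.
\end{theorem}

The reduction to $\alpha_1$ is modeled on Schwede's argument, and a criterion of this kind at height one appears in \cite{Roi}. Barnes and Roitzheim \cite{BR} study the related question in which the action of the whole stable homotopy category is prescribed. We do not decide rigidity in the range between Theorem \ref{thm:main} and the algebraic range, and we do not claim that $\Phi$ itself lifts to an equivalence of $\infty$-categories.

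The proof of Theorem \ref{thm:criterion} does not use the homotopy groups of $\one$. We study the spectrum $A=\map_{\cC}(\Phi\one,\Phi E_n)$, which has the homotopy groups of $E_n$ and an action of the twisted group ring of the Morava stabilizer group. This action shows that once $v_1$ acts correctly on $A$, so do $v_2,\dots,v_n$, and hence $A\simeq E_n$. A compactness argument then identifies the endomorphisms of $\Phi E_n$ with those of $A$. The hypothesis on $\alpha^{\cC}$ is forced by the mod $2$ Moore spectrum at $p=2$, and by a differential in the homotopy fixed point spectral sequence of a subgroup of order $p$ at odd primes.

\section{Background}\label{sec:background}

\subsection*{Morava \texorpdfstring{$E$}{E}-theory and its endomorphisms}
Put $q=2p-2$. Let $E=E_n$ be the Morava $E$-theory of the Honda formal group law over $\FF_{p^n}$, so that
\[
E_*=W(\FF_{p^n})\br{u_1,\dots,u_{n-1}}[u^{\pm1}],\qquad |u|=-2 .
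\]
Write $BP_*=\ZZ_{(p)}[V_1,V_2,\dots]$ with Hazewinkel's generators and $V_0=p$. We orient $E$ so that $V_k$ maps to $v_k=u_ku^{1-p^k}$ for $0<k<n$ and $V_n$ maps to $v_n=u^{1-p^n}$. It will be important to distinguish $V_k$ from $v_k$. Let
\[
I_k=(p,v_1,\dots,v_{k-1})\subset E_*,\qquad \mm=I_n,\qquad K_*=E_*/\mm ,
\]
and let $K$ be the quotient $E$-module with homotopy groups $K_*$.

The group $\GG=\SS_n\rtimes\Gal(\FF_{p^n}/\FF_p)$ acts on $E$, and $v_k$ is invariant modulo $I_k$. The subgroup $\ZZ_p^\times$ is central and acts on $E_{2m}$ by $a\mapsto a^{\pm m}$, the sign depending on conventions. In particular $E_q^{\GG}=0$. For $\gamma\in\GG$ put
\[
\tau(\gamma)=(\gamma v_1-v_1)/p\in E_q .
\]
Let $\gamma_0=1+S\in\SS_n$, where $S$ is the Frobenius endomorphism of the Honda formal group law. Then $\gamma_0$ acts trivially on $K_*$ and $\tau(\gamma_0)$ is a unit.

By \cite[Theorem 5.5]{Hov} (see also \cite[Section 2]{Bob}), the graded ring $\pi_*F(E,E)$ is the completed twisted group ring
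\[
\Lambda=E_*\br{\GG},\qquad \gamma\cdot y=\gamma(y)\cdot\gamma .
\]
We view elements of $\Lambda_t$ as finitely additive $E_t$-valued measures on the clopen subsets of $\GG$. Each $\Lambda_t$ is compact and acts continuously on $E_*$.

\begin{lemma}\label{lem:faithful}
The action of $\Lambda$ on $E_*$ is faithful.
\end{lemma}
\begin{proof}
An even degree self-map $\lambda$ of $E$ which is zero on homotopy groups is rationally zero. It therefore vanishes on every finite spectrum with even cells mapping to $E$, since the $E$-cohomology of such a spectrum is torsion free. By \cite[Proposition 2.12]{HS}, $\lambda$ is then a phantom map, and by \cite[Corollary 2.15]{HS} it is zero.
\end{proof}

The next two facts are well known, and we include short proofs. Let $Z=\{a\in\ZZ_p^\times : a\equiv 1 \bmod p\}$.

\begin{lemma}\label{lem:invariants}
\begin{enumerate}
\item For $n\geq2$, the kernel of the action of $\GG$ on $E_*/p$ is $Z$.
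\item For $1\leq k\leq n$, the $\GG$-invariants of $E_*/I_k$ in degree $|v_k|$ are $\FF_p\cdot v_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $1\leq k<n$. An element of $\GG$ acting trivially on $E_0/I_k$ lies in $\SS_n$ and lifts to an automorphism of the universal deformation over $E_0/I_k$. Over the fraction field this formal group has height $k$. So its endomorphism ring has $\ZZ_p$-rank at most $k^2$, and equals $\ZZ_p$ if $k=1$. This proves (1). It also shows that no open subgroup of $\SS_n$ acts trivially on $E_0/I_{n-1}$.

Part (2) is clear for $k=n$. For $k<n$ we show by descending induction that an $\SS_n$-invariant homogeneous element $y\neq0$ of $E_*/I_k$, of degree $t\leq|v_k|$, is an $\FF_{p^n}$-multiple of $1$ or of $v_k$. Taking Galois invariants then gives (2).

Let $k=n-1$. The field $\FF_{p^n}(\!(u_{n-1})\!)$ has no non-constant $\SS_n$-invariant. Indeed, otherwise it would be finite over its fixed field, and an open subgroup would act trivially. Hence $y^{|v_k|}v_k^{-t}$ is constant. So $t=a|v_k|$, where $a\geq 0$ is the valuation of $y$, and $yv_k^{-a}$ is constant.

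For $k<n-1$ write $y=v_k^ay'$ with $y'\not\equiv 0\bmod v_k$. Then $y'$ is invariant of degree less than $|v_{k+1}|$, so by induction it has degree zero and is congruent to a constant $b$ modulo $v_k$. Thus again $t=a|v_k|$. The element $y-bv_k^a$ is invariant, with the same degree and larger $v_k$-adic valuation, so it is zero.
\end{proof}

\subsection*{Local spectra and comodules}
Let $W_n$ be a finite spectrum of type $n$. We use the following results of Hovey and Strickland \cite{HS}.
\begin{enumerate}
\item[(H1)] The spectrum $L_{K(n)}S^0$ lies in the thick subcategory generated by $E$ \cite[Theorem 8.9]{HS}.
\item[(H2)] The spectrum $L_{K(n)}W_n\simeq L_nW_n$ is a compact generator of $\Sp_{K(n)}$. A $K(n)$-local spectrum $X$ is compact in $\Sp_{K(n)}$ if and only if $E^*X$ is finite in each degree \cite[Theorems 7.3 and 8.5]{HS}.
\item[(H3)] If $K^*X$ is even, then $E^*X\to K^*X$ is onto \cite[Proposition 2.5]{HS}.
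\end{enumerate}

For a left $BP_*BP$-comodule $N$ with coaction $\psi$, write $H^s(N)$ for $\Ext^{s,*}_{BP_*BP}(BP_*,N)$. Every non-zero comodule has a non-zero primitive, since it is a union of finitely generated subcomodules. The functor $E_*\otimes_{BP_*}-$ is exact on comodules \cite{Lan}. The primitives of $V_n^{-1}BP_*/(V_0,\dots,V_{n-1})$ are $\FF_p[V_n^{\pm1}]$. Finally $\eta_R(V_1)=V_1+pt_1$, and for $k\geq2$ we have \cite[Corollary 4.3.21]{Rav}
\begin{equation}\label{eq:etaR}
\eta_R(V_k)\equiv V_k+V_{k-1}t_1^{p^{k-1}}-V_{k-1}^pt_1 \mod (V_0,\dots,V_{k-2}).
\end{equation}
Choose $\tilde\alpha\in\pi_q(S^0/p)$ with Hurewicz image $V_1\in BP_q/p$, and let $\alpha_1\in\pi_{q-1}S^0$ be its projection to the top cell.

\subsection*{Enhancements}
Let $\cT$ be $h\Sp_{K(n)}$ or $h\Sp_{E(n)}$, with unit $\one$. By a \emph{height of $\cT$} we mean $k=n$ in the first case, and any $1\leq k\leq n$ in the second. Then $E_k$ is an object of $\cT$.

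Fix a height $k$, and let $\xi\in\pi_{q-1}\one$ satisfy $p\xi=0$. Lift $\xi$ to $\pi_q(\one/p)$ and take the Hurewicz image in $(E_k)_q/p$. The result is invariant, and it does not depend on the lift because $(E_k)_q$ has no invariants. By Lemma \ref{lem:invariants} it equals
\[
c_k(\xi)v_1\quad\text{for some } c_k(\xi)\in\FF_p .
\]
Up to sign this class is the Toda bracket $\langle\iota,\xi,p\rangle$. The function $c_k$ is additive, and $c_k(\alpha_1)=1$. Since $(\gamma_0-1)\langle\iota,\xi,p\rangle=\pm\langle\gamma_0-1,\iota,\xi\rangle p$, we have
\begin{equation}\label{eq:bracket}
\langle\gamma_0-1,\iota,\xi\rangle\equiv\pm c_k(\xi)\tau(\gamma_0)\mod\mm .
\end{equation}

Now let $(\cC,\Phi)$ be an enhancement, and use $\Phi$ to identify $\cT$ with $h\cC$. There is an adjunction
\[
G\colon\Sp\rightleftarrows\cC\,\colon U,\qquad G(S^0)=\one,\qquad U=\map_{\cC}(\one,-),
\]
and $\pi_*UX=\pi_*X$. We put $\alpha^{\cC}=G(\alpha_1)$. The hypothesis of Theorem \ref{thm:criterion} says that $c_k(\alpha^{\cC})\neq0$ for each height $k$ of $\cT$.

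\section{Action of \texorpdfstring{$v_1$}{v1} on function spectra}\label{sec:action}

In this section and the next, $p$ and $n$ are arbitrary. A \emph{realization} is an associative ring spectrum $\cE$ and a left $\cE$-module $A$, together with an isomorphism of graded rings $\pi_*\cE\cong\Lambda$ and an isomorphism of $\Lambda$-modules $\pi_*A\cong E_*$. Let $\iota\in\pi_0A$ correspond to $1$. The class
\[
\tilde\alpha\wedge\iota\in\pi_q(S^0/p\wedge A)=E_q/p
\]
is $\GG$-invariant, so it equals $cv_1$ for some $c\in\FF_p$. We call $c$ the \emph{invariant} of the realization. The pair $(F(E,E),E)$ is a realization with $c=1$.

If $n$ is a height of $\cT$ and $\cC$ is an enhancement, then
\begin{equation}\label{eq:realization}
\cE=\map_{\cC}(E,E),\qquad A=UE
\end{equation}
is a realization. As $G$ is exact, the adjunction identifies the bracket $\langle\iota,\alpha_1,p\rangle\subset\pi_qA$ with the bracket $\langle\iota,\alpha^{\cC},p\rangle$ formed in $\cT$. So $c=\pm c_n(\alpha^{\cC})$. Our goal is the following statement, which we prove at the end of Section \ref{sec:recognize}.

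\begin{theorem}\label{thm:recognition}
Let $(\cE,A)$ be a realization with $c\neq0$. Then $A\simeq E$ as spectra, and the action map $\cE\to F(A,A)$ is an equivalence.
\end{theorem}

Fix a realization and put $\cF=BP_*A$. The ring $\Lambda$ acts on $\cF$ by comodule maps. Thus $\cF$ carries commuting actions of $BP_*$ and of $E_*\subset\Lambda$, which are unrelated at the outset.

\begin{lemma}\label{lem:acyclic}
The comodule $\cF$ is even and torsion free. We have $H^0(\cF)=\pi_*A=E_*$ and $H^s(\cF)=0$ for $s>0$.
\end{lemma}
\begin{proof}
The cobar complex of $\cF$ is $\pi_*(BP^{\wedge\bullet+1}\wedge A)$. Filter it by the skeleta of $BP^{\wedge\bullet+1}$. The filtration is increasing, exhaustive and bounded below. The Atiyah--Hirzebruch spectral sequences collapse by evenness, so the associated graded complex is $(H_*BP)^{\otimes\bullet+1}\otimes\pi_*A$. This is even and torsion free. It is a resolution of $\pi_*A$, because $\ZZ_{(p)}\to H_*BP$ is split.
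\end{proof}

\begin{lemma}\label{lem:rho}
Let $n\geq2$. There is an element $f\in\ZZ_p\br{Z}$, with augmentation congruent to $c$ modulo $p$, such that
\[
\rho=v_1f\in\Lambda_q
\]
is central modulo $p$ and acts on $\cF/p$ as multiplication by $V_1$.
\end{lemma}
\begin{proof}
Let $\bar\rho=\tilde\alpha\wedge1\in\pi_q(S^0/p\wedge\cE)=\Lambda_q/p$. For $\lambda\in\Lambda$, both $\lambda\bar\rho$ and $\bar\rho\lambda$ equal $\tilde\alpha\wedge\lambda$, so $\bar\rho$ is central in $\Lambda/p$. Take any lift $\rho\in\Lambda_q$. The map $\tilde\alpha\wedge A\colon\Sigma^qA\to S^0/p\wedge A$ is $\rho$ followed by the inclusion of the bottom cell. Applying $BP_*$, we see that $\rho$ and $V_1$ agree on $\cF/p$. Applying $\pi_*$, we see that $\bar\rho\cdot1=cv_1$.

We claim that the measure $\bar\rho$ is supported on $Z$. Let $\gamma_1\notin Z$. By Lemma \ref{lem:invariants} there is a homogeneous $y\in E_*/p$ such that the function $h(\gamma)=\gamma y-y$ is non-zero at $\gamma_1$. Let $a$ be the $\mm$-adic order of $h(\gamma_1)$, and choose a clopen neighborhood $O$ of $\gamma_1$ on which $h\equiv h(\gamma_1)\bmod\mm^{a+1}$. Since $\bar\rho$ commutes with $y$, the integral of $h$ against $\bar\rho$ vanishes on every clopen set. Suppose that $\bar\rho$ is non-zero on $O$, and choose a clopen $O'\subset O$ for which the order $b$ of $\bar\rho(O')$ is minimal. Then
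\[
0=\int_{O'}h\,d\bar\rho\equiv h(\gamma_1)\bar\rho(O')\mod\mm^{a+b+1}.
\]
This is impossible, since the associated graded ring of $E_*/p$ is a domain. The claim follows.

As $Z$ is central in $\GG$ and $\bar\rho$ commutes with $\GG$, the values of $\bar\rho$ are $\GG$-invariant. By Lemma \ref{lem:invariants} they lie in $\FF_pv_1$. So $\bar\rho=v_1\bar f$ with $\bar f\in\FF_p\br{Z}$ of augmentation $c$, and we take for $f$ any lift of $\bar f$.
\end{proof}

Both $\Lambda$ and $\cF$ are torsion free. So for $n\geq 2$ we can define a derivation $\partial$ of $\Lambda$ and a $BP_*$-linear operator $Y$ on $\cF$ by
\[
\partial\lambda=\frac{\lambda\rho-\rho\lambda}{p},\qquad Y=\frac{\rho-V_1}{p}.
\]

\begin{lemma}\label{lem:Y}
Let $n\geq 2$, let $r$ be a power of $p$, and let $\gamma\in\GG$. Then
\begin{enumerate}
\item $\psi(Y^r\iota)\equiv1\otimes Y^r\iota+t_1^r\otimes\iota$ modulo $p$;
\item $(\gamma-1)Y^r\iota\equiv(\partial^r\gamma)\iota$ modulo $p$;
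\item $(\partial^r\gamma)\cdot1\equiv(c\,\tau(\gamma))^r$ in $E_*/\mm$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\rho$ is a comodule map and $\eta_R(V_1)=V_1+pt_1$, so $\psi Y=(1\otimes Y+t_1)\psi$. The operators $1\otimes Y$ and $t_1$ commute. Taking $r$-th powers gives (1).

As operators on $\cF$ we have $\lambda Y-Y\lambda=\partial\lambda$. Left and right multiplication by $Y$ commute, so $\partial^r\gamma\equiv\gamma Y^r-Y^r\gamma$ modulo $p$. Since $\gamma\iota=\iota$, this gives (2).

The group $Z$ acts trivially on $E_*/p$, so $f$ commutes with $E_*$ modulo $p$, and $\partial y\in v_1\Lambda$ for $y\in E_*$. Also $fv_1-v_1f\in pv_1\ZZ_p\br{Z}$, so $\partial f\in v_1\Lambda$. As $n\geq2$, we have $v_1\in\mm$. Hence $\partial$ preserves the two-sided ideal $\mm\Lambda$ and carries $\tau(\gamma)f$ into it. Now $\partial\gamma=\tau(\gamma)f\gamma$, so by induction
\[
\partial^r\gamma\equiv(\tau(\gamma)f)^r\gamma\mod\mm\Lambda .
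\]
The element $f$ acts on $K_*$ as multiplication by $c$, and (3) follows.
\end{proof}

\section{Recognizing \texorpdfstring{$E$}{E}}\label{sec:recognize}

We now assume that $c\neq0$. Put $\cF_k=\cF/(V_0,\dots,V_{k-1})\cF$, so that $\cF_0=\cF$, and put $v_0=p$.

\begin{proposition}\label{prop:induction}
For $0\leq k\leq n$ the following hold.
\begin{enumerate}
\item $H^s(\cF_k)=0$ for $s>0$, and the map $E_*=H^0(\cF)\to H^0(\cF_k)$ induces an isomorphism $E_*/I_k\cong H^0(\cF_k)$.
\item $V_k$ is injective on $\cF_k$. It acts on $H^0(\cF_k)$ as $\epsilon_kv_k$, with $\epsilon_k\in\FF_p^\times$ for $k>0$ and $\epsilon_0=1$.
\end{enumerate}
Moreover, $V_n$ is bijective on $\cF_n$.
\end{proposition}
\begin{proof}
The case $k=0$ is Lemma \ref{lem:acyclic}. Let $k\geq1$ and assume both statements for $k-1$. Then (1) follows from the long exact sequence of
\[
0\to\Sigma^{|V_{k-1}|}\cF_{k-1}\xrightarrow{V_{k-1}}\cF_{k-1}\to\cF_k\to0 .
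\]
The action of $V_k$ on $H^0(\cF_k)=E_*/I_k$ commutes with $\Lambda$, so it is multiplication by a $\GG$-invariant element. By Lemma \ref{lem:invariants} this element is $\epsilon_kv_k$ for some $\epsilon_k\in\FF_p$. We must show that $\epsilon_k\neq0$.

For $k=1$ we have $\epsilon_1=c$, since $\tilde\alpha$ has Hurewicz image $V_1$. Let $k\geq2$ and $r=p^{k-1}$. By \eqref{eq:etaR} and Lemma \ref{lem:Y}(1), the element
\[
z=V_k\iota+V_{k-1}Y^r\iota-V_{k-1}^pY\iota\in\cF_{k-1}
\]
is primitive. We regard it as an element of $E_*/I_{k-1}$. It reduces to $\epsilon_kv_k$ modulo $v_{k-1}$. By Lemma \ref{lem:Y}(2),
\[
(\gamma_0-1)z=\epsilon_{k-1}v_{k-1}\bigl((\partial^r\gamma_0)\cdot1-v_{k-1}^{p-1}(\partial\gamma_0)\cdot1\bigr).
\]
Here $v_{k-1}\in\mm$, and $(\partial^r\gamma_0)\cdot1$ is a unit by Lemma \ref{lem:Y}(3). So $(\gamma_0-1)z$ is a unit multiple of $v_{k-1}$.

If $\epsilon_k=0$, then $z=v_{k-1}b$ for some $b$. Since $\gamma_0$ acts trivially on $K_*$, we get
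\[
(\gamma_0-1)z=v_{k-1}(\gamma_0-1)b\in v_{k-1}\mm ,
\]
which is a contradiction. Hence $\epsilon_k\neq0$.

It follows that $V_k$ is injective on $H^0(\cF_k)$. Its kernel on $\cF_k$ has no primitives, so it is zero. For $k=n$ the action on $H^0(\cF_n)$ is bijective and $H^1(\cF_n)=0$. So the cokernel of $V_n$ has no primitives either.
\end{proof}

\begin{proposition}\label{prop:AisE}
There is an equivalence of spectra $A\simeq E$.
\end{proposition}
\begin{proof}
Let $H=H^0(\cF_n)$. Both $H$ and $K_*$ are graded vector spaces over the graded field $\FF_p[V_n^{\pm1}]$, and they have the same order in each degree. Choose an $\FF_p[V_n^{\pm1}]$-linear isomorphism $\chi\colon H\to K_*$.

By Proposition \ref{prop:induction} and Landweber exactness, $p,V_1,\dots,V_{n-1}$ is a regular sequence on $E_*A=E_*\otimes_{BP_*}\cF$. Hence $K_*A=K_*\otimes_{BP_*}\cF_n$, which is even. The comodule map
\[
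V_n^{-1}BP_*/(V_0,\dots,V_{n-1})\otimes_{\FF_p[V_n^{\pm1}]}H\longrightarrow\cF_n
\]
is injective on primitives, and so it is injective. Applying $E_*\otimes_{BP_*}-$, we find that $K_*\otimes_{\FF_p[V_n^{\pm1}]}H\to K_*A$ is injective. Therefore $\chi$ extends to an element of $\Hom_{K_*}(K_*A,K_*)=K^*A$ of degree zero. By (H3), this element lifts to a map $\varphi\colon A\to E$.

Proposition \ref{prop:induction} also applies to the realization $(F(E,E),E)$. Write $\cF^E_k$ for the corresponding quotients of $BP_*E$. The identification $H^0(\cF_n^E)=K_*$ is induced by the multiplication $BP_*E\to E_*$. So the map
\[
\varphi_k\colon H^0(\cF_k)\to H^0(\cF_k^E)
\]
induced by $\varphi$ is the isomorphism $\chi$ when $k=n$. For $k<n$, the source and target of $\varphi_k$ are $V_k$-torsion free and degreewise $V_k$-adically complete, and $\varphi_k$ reduces to $\varphi_{k+1}$ modulo $V_k$. By descending induction every $\varphi_k$ is an isomorphism. In particular $\varphi_0=\pi_*\varphi$ is one.
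\end{proof}

The equivalence $\varphi$ need not be $E_*$-linear on homotopy groups. The next lemma shows that this does not matter. Using Lemma \ref{lem:faithful}, we regard $\Lambda$ as a ring of additive endomorphisms of $E_*$.

\begin{lemma}\label{lem:conjugate}
Let $h$ be an automorphism of the graded abelian group $E_*$. If $h\Lambda h^{-1}\subseteq\Lambda$, then $h\Lambda h^{-1}=\Lambda$.
\end{lemma}
\begin{proof}
Let $\mathcal S_N$ be the set of graded $\Lambda$-submodules $\mathfrak a\subseteq E_*$ such that $E_0/\mathfrak a_0$ has at most $N$ elements. These are ideals containing $\mm^N$, so $\mathcal S_N$ is finite. If $\mathfrak a\in\mathcal S_N$ and $\lambda\in\Lambda$, then
\[
\lambda h^{-1}\mathfrak a=h^{-1}(h\lambda h^{-1})\mathfrak a\subseteq h^{-1}\mathfrak a .
\]
So $\mathfrak a\mapsto h^{-1}\mathfrak a$ is an injective self-map of $\mathcal S_N$, hence a permutation. It follows that $h$ preserves the intersection $\mathfrak b_N$ of all members of $\mathcal S_N$.

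Every power of $\mm$ belongs to some $\mathcal S_N$, so the ideals $\mathfrak b_N$ define the $\mm$-adic topology. Since $E_*/\mathfrak b_N$ is finite in each degree, $h^{m!}$ and $h^{-m!}$ converge to the identity, uniformly on each $E_t$. For $\lambda\in\Lambda_t$, the elements
\[
h^{m!-1}\lambda h^{1-m!}\in\Lambda_t
\]
therefore converge pointwise to $h^{-1}\lambda h$. As $\Lambda_t$ is compact, $h^{-1}\lambda h\in\Lambda_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recognition}]
Let $\varphi\colon A\to E$ be an equivalence and put $h=\pi_*\varphi$. On homotopy groups the composite $\cE\to F(A,A)\simeq F(E,E)$ is a map $\Lambda\to\Lambda$. As an operator on $E_*$, the image of $\lambda$ is $h\lambda h^{-1}$. The map is injective by Lemma \ref{lem:faithful} and surjective by Lemma \ref{lem:conjugate}.
\end{proof}

\section{Rigidity at \texorpdfstring{$p=2$}{p=2}}\label{sec:two}

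We first prove the criterion, which holds at every prime.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $k$ be a height of $\cT$. Apply Theorem \ref{thm:recognition} to the realization \eqref{eq:realization} at height $k$. It shows that $UE_k\simeq E_k$, and that $U$ is an equivalence from the thick subcategory of $\cC$ generated by $E_k$ to the thick subcategory of $\Sp$ generated by $E_k$. In particular, on this subcategory we have $E_k^*(UX)\cong E_k^*X$. By (H1) and (H2), the compact $K(k)$-local spectra are exactly the objects of this subcategory with degreewise finite $E_k$-cohomology. So $U$ restricts to an equivalence between the two subcategories of such objects.

We also record the following observation. Suppose that
\begin{equation}\label{eq:unit}
U\colon[\one,E_k]_*\to[U\one,UE_k]_*
\end{equation}
is an isomorphism. Restriction along the unit $S^0\to U\one$ is a left inverse to \eqref{eq:unit}. So the unit is an isomorphism on $E_k$-cohomology, and hence a $K(k)$-equivalence.

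Let $\cT=h\Sp_{K(n)}$. Compactness and generation depend only on the triangulated category. So $\cC$ is compactly generated, and the equivalence of compact objects extends to an equivalence $U'\colon\cC\to\Sp_{K(n)}$. By (H1) the object $\one$ lies in the thick subcategory generated by $E$. Thus $U\one$ is $K(n)$-local and \eqref{eq:unit} is an isomorphism, so $U\one\simeq L_{K(n)}S^0$. For compact $X$ we have natural equivalences
\[
F(U'X,U\one)\simeq\map_{\cC}(X,\one)\simeq F(U'X,U'\one),
\]
so $U'\one\simeq U\one$. It follows that $U\simeq F(L_{K(n)}S^0,U'(-))\simeq U'$.

Now let $\cT=h\Sp_{E(n)}$. Here $\one$ is a compact generator, so $U$ preserves colimits. Put $E_0=H\QQ$ and $W_0=S^0$; the conclusions of the first two paragraphs hold trivially for $k=0$. For $0\leq j\leq n$, let $\cM_j$ be the localizing subcategory generated by $L_jW_j$. It contains the $j$-th monochromatic layer of the sphere, so the $\cM_j$ together generate $\cT$. By the first paragraph, $U$ carries $\cM_j$ into $\cM_j$. In particular $U\one$ is $E(n)$-local.

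Fix $0\leq k\leq n$, and consider the map of cohomology theories
\[
[X,E_k]_*\to[UX,UE_k]_* .
\]
It is an isomorphism for $X=L_kW_k$. For $X=L_jW_j$ with $j\neq k$ both sides vanish, since objects of $\cM_j$ are $K(k)$-acyclic. So it is an isomorphism for all $X$, including $X=\one$. Hence $S^0\to U\one$ is a $K(k)$-equivalence for all $0\leq k\leq n$, and the ring spectrum $U\one=\map_{\cC}(\one,\one)$ is $L_nS^0$. By the Schwede--Shipley theorem \cite{SS}, \cite[Theorem 7.1.2.1]{HA}, the functor $U$ identifies $\cC$ with the category of $L_nS^0$-modules, which is $\Sp_{E(n)}$.
\end{proof}

The use of the Moore spectrum in the next lemma is due to Schwede \cite{Sch01}.

\begin{lemma}\label{lem:two}
Let $p=2$. For every enhancement $\cC$ and every height $k$ of $\cT$ we have $c_k(\alpha^{\cC})=1$.
\end{lemma}
\begin{proof}
Let $i$ and $j$ be the inclusion of the bottom cell and the projection to the top cell of $S^0/2$. Then $2\cdot\mathrm{id}=i\eta j$. Both $G$ and the localization functor are exact, so on the cone $\one/2$ in $\cT$ we have
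\[
i\alpha^{\cC}j=2\cdot\mathrm{id}=i\eta j .
\]
Put $\xi=\eta-\alpha^{\cC}$. Then $i\xi j=0$, so $\xi j=2y$ for some $y\colon\one/2\to\one$.

Write $E=E_k$. Since $E^0(\one/2)=0$, the bracket $\langle\gamma_0-1,\iota,y\rangle$ is defined. It lies in the quotient of $E^0(\Sigma\one/2)=\pi_2E/2$ by the image of $\gamma_0-1$, and it is additive in $y$. The image of $\langle\gamma_0-1,\iota,\xi\rangle$ in this quotient is $\langle\gamma_0-1,\iota,2y\rangle=0$. So $\langle\gamma_0-1,\iota,\xi\rangle$ vanishes modulo $\mm$. By \eqref{eq:bracket}, $c_k(\xi)=0$.
\end{proof}

Theorem \ref{thm:criterion} and Lemma \ref{lem:two} prove Theorem \ref{thm:main} at $p=2$.

\section{Rigidity at odd primes}\label{sec:odd}

Let $p$ be odd, and let $n$ be a height of $\cT$ divisible by $p-1$. In this section $\ZZ$ stands for $\ZZ_{(p)}$. For a cyclic group $C=\langle g\rangle$ of order $p$, let $x\in H^2(C;\ZZ)$ be a generator. For a torsion free $C$-module $N$, let $\delta\colon H^0(C;N/p)\to H^1(C;N)$ be the connecting map. The proof of the next lemma is the method of detection by formal modules used in \cite{HHR}, which goes back to \cite{Rav78}.

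\begin{lemma}\label{lem:Cp}
There is a subgroup $C\subset\SS_n$ of order $p$ such that $\delta(v_1)\neq0$ in $H^1(C;E_q)$.
\end{lemma}
\begin{proof}
Choose a totally ramified extension $L/\QQ_p$ of degree $n$ containing a primitive $p$-th root of unity $\zeta$, and a uniformizer $\varpi$. The formal $\cO_L$-module with logarithm $\sum_i X^{p^i}/\varpi^i$ has reduction of height $n$. Let $\cO$ be the ring of integers of the completed maximal unramified extension of $L$. We obtain an embedding $\cO_L^\times\subset\SS_n$ and a classifying map $E_*\to\cO[u^{\pm1}]$. This map is equivariant if $a\in\cO_L^\times$ fixes $\cO$ and multiplies $u$ by $a^{\pm1}$. Modulo $p$, it sends $v_1$ to a unit multiple of $p/\varpi$, which is non-zero.

Let $C=\langle\zeta\rangle$. If $\delta(v_1)=0$, then some $v_1+pb$ is $C$-invariant. Its image in $\cO u^{1-p}$ is zero, because $\zeta^{1-p}\neq1$. This is a contradiction.
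\end{proof}

Fix such a $C$. Let $\mu\subset\ZZ_p^\times$ be the group of roots of unity and $E'=E^{h\mu}$. This is a retract of $E$. Both $E'_*$ and
\[
\Lambda'=\pi_*F(E',E')=E'_*\br{\GG/\mu}
\]
are concentrated in degrees divisible by $q$, and $E'_{iq}=E_{iq}$. Give $EC$ one free cell in each dimension, and let $X^j$ be the spectrum of equivariant maps from the $j$-skeleton of $EC$ to $E'$. The tower $\{X^j\}$ has fibers $\Sigma^{-j}E'$ and gives the homotopy fixed point spectral sequence
\begin{equation}\label{eq:hfpss}
E_2^{s,t}=H^s(C;E'_t)\Longrightarrow\pi_{t-s}(E')^{hC}.
\end{equation}
Its first possible differential is $d_{2p-1}$. The spectral sequence is defined by a sequence of triangles in $\cT$, so its differentials do not depend on an enhancement.

\begin{proposition}\label{prop:differential}
For every enhancement $\cC$, the class $d_{2p-1}(x^{p-1})$ in \eqref{eq:hfpss} is a unit multiple of
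\[
c_n(\alpha^{\cC})\,x^{2p-2}\delta(v_1)\in H^{4p-3}(C;E_q).
\]
\end{proposition}

In $\Sp$ this is a form of Toda's differential. The difficulty is that in $\cC$ the group $C$ is only known to act on $E'$ up to homotopy. We get around this by describing the differential through a class in topological Hochschild cohomology, in the spirit of Sagave's universal Toda brackets \cite{Sag}.

\subsection*{Extensions of bimodules}
Let $R$ be a discrete ring, regarded as a ring spectrum. Bimodules are taken over the sphere spectrum, and tensor products are derived. An \emph{extension} of $R$ by a bimodule $J$ is a fiber sequence of bimodules $J\to Q\to R$. It is classified by a class $\theta\in[R,\Sigma J]$.

A \emph{section} over a left $R$-module $P$ is an $R$-linear section $\sigma$ of $Q\otimes_RP\to P$. One exists exactly when $\theta\otimes P=0$. Given a section and a map $\phi\colon P\to\Sigma^sP$, put
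\[
d_\sigma\phi=(Q\otimes\phi)\sigma-\sigma\phi\in[P,\Sigma^sJ\otimes_RP].
\]
Sections can be pushed forward along bimodule maps $J\to J'$ and added in Baer sums, and $d_\sigma$ is compatible with both operations. Any other section has the form $\sigma+t$ with $t\in[P,J\otimes_RP]$, and
\begin{equation}\label{eq:change}
d_{\sigma+t}\phi-d_\sigma\phi=(J\otimes\phi)t-t\phi .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:differential}]
Put $\Gamma=\ZZ[C]$, $\cE'=\map_{\cC}(E',E')$ and $A'=UE'$. As in Lemma \ref{lem:rho}, the class $\bar\rho=\tilde\alpha\wedge1\in\Lambda'_q/p$ is central, and $\bar\rho\cdot1=\pm c_n(\alpha^{\cC})v_1$.

\emph{Step 1: the differential comes from a section.}
Consider the left $\cE'$-modules $\cX_j=\map_{\cC}(X^j,E')$ and their colimit $\cX$. This is a cell module with one cell in each dimension. Its cellular complex is $\Lambda'$ tensored with the periodic resolution of $\ZZ$ over $\Gamma$. Since $C$ acts freely on $\GG/\mu$, the ring $\Lambda'$ is flat over $\Gamma$, and so $\pi_*\cX=\Lambda'\otimes_\Gamma\ZZ$.

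We have $\map_{\cE'}(\cX_j,A')\simeq\map_{\cC}(\one,X^j)$. Thus \eqref{eq:hfpss} is the universal coefficient spectral sequence for $\cE'$-module maps $\cX\to A'$. The unit maps $\one\to X^j$ give a module map $\cX\to A'$, which is $\lambda\otimes1\mapsto\lambda\cdot1$ on homotopy groups. By naturality it is enough to consider the spectral sequence for maps $\cX\to\cX$, whose $E_2$-term is $H^*(C;\pi_*\cX)$. There we will show that $d_{2p-1}(x^{p-1})$ is a unit multiple of $x^{2p-2}\delta(\bar\rho)$.

Put $e=\tau_{\geq0}\cE'$, $R=\pi_0e$ and $B=\pi_qe$, and let
\[
P=\pi_0\cX=R\otimes_\Gamma\ZZ,\qquad M=\pi_q\cX=B\otimes_RP=B\otimes_\Gamma\ZZ .
\]
Since $\pi_ie=0$ for $0<i<q$, the bimodule $Q=\tau_{\leq q+1}(R\otimes_eR)$ is an extension of $R$ by $\Sigma^{q+1}B$. The $e$-module $\cX^+=\tau_{\geq0}\cX$ satisfies $R\otimes_e\cX^+\simeq P$ and $\cE'\otimes_e\cX^+\simeq\cX$. The truncation map $\cX^+\to P$ therefore gives a section
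\[
\sigma\colon P\simeq R\otimes_e\cX^+\to R\otimes_eP\to Q\otimes_RP .
\]
The first $k$-invariant $P\to\Sigma^{q+1}M$ of $\cX^+$ is adjoint to an $R$-linear map out of $R\otimes_eP$. This factors through a map $\kappa\colon Q\otimes_RP\to\Sigma^{q+1}M$. We have $\kappa\sigma=0$, and $\kappa$ restricts to the identity on the fiber, up to sign.

As with the Atiyah--Hirzebruch spectral sequence, our spectral sequence agrees from $E_2$ on with the one given by the Postnikov tower of the target. So for $\phi\in\Ext^s_R(P,P)$ we get, up to sign,
\[
d_{2p-1}\phi=\kappa(Q\otimes\phi)\sigma=\pm d_\sigma\phi .
\]
Restrict $Q$ to $\Gamma$-bimodules and pull it back along $\Gamma\to R$. The result is an extension of $\Gamma$ with class
\[
\theta\in\THH^{2p}(\Gamma;B)=[\Gamma,\Sigma^{2p}B].
\]
By adjunction $\sigma$ gives a section of it over the $\Gamma$-module $\ZZ$, which we also call $\sigma$. We need to compute $d_\sigma(x^{p-1})$ for this extension.

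\emph{Step 2: decomposing $\theta$.}
The bimodule $\tau_{\leq q+1}(\ZZ\wedge\ZZ)$ is an extension of $\ZZ$ by $\Sigma^q\FF_p$. Let $\omega$ be its class. The unit of $e$ gives a map from this extension to $Q$. On fibers it is the suspension of the map
\[
\Sigma^{q-1}\FF_p=\tau_{[1,q]}S^0_{(p)}\longrightarrow\tau_{[1,q]}e=\Sigma^qB .
\]
On $\pi_q(-/p)$ this map sends $\tilde\alpha$ to $\bar\rho$. So it is the class $\delta\bar\rho\in\Ext(\FF_p,B)$ corresponding to $\bar\rho\in B/p$, once we fix the sign of the identification with $\FF_p$. Hence $\theta$ restricts to $\delta\bar\rho\circ\omega$ in $\THH^{2p}(\ZZ;B)$.

Smashing with $C_+$ turns $\omega$ into an extension of $\Gamma$ by $\Sigma^q\Gamma/p$. Since $\bar\rho$ is central, $\delta\bar\rho$ extends to a bimodule map $\Gamma/p\to\Sigma B$. Let $\theta_0\in\THH^{2p}(\Gamma;B)$ be the resulting pushforward of $\omega$.

There is a spectral sequence
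\[
H^a(C;\THH^b(\ZZ;B))\Longrightarrow\THH^{a+b}(\Gamma;B),
\]
where $C$ acts by conjugation on $B$. We write $B^{\ad}$ for this $C$-module. By B\"okstedt's calculation \cite{Bok}, $\THH_i(\ZZ)$ vanishes for $0<i<2p-1$ and is $\FF_p$ for $i=2p-1$. As $B$ is torsion free, $\THH^b(\ZZ;B)=0$ for $0<b<2p$. Therefore
\[
\theta_1=\theta-\theta_0
\]
comes from the ordinary Hochschild cohomology group $H^{2p}(C;B^{\ad})$.

The extension $\omega$ has a section over $\ZZ$, given by the left unit $\ZZ\to\ZZ\wedge\ZZ$. For this section, $d$ is induced by the difference of the right and left units. That difference is a unit multiple of the Steenrod operation $\mathcal P^1\colon\ZZ\to\Sigma^q\FF_p$, and $\mathcal P^1x^{p-1}=-x^{2p-2}$. Hence $\theta_0$ has a section $\sigma_0$ over $\ZZ$ such that
\begin{equation}\label{eq:theta0}
d_{\sigma_0}(x^{p-1})\ \text{ is a unit multiple of }\ x^{2p-2}\delta(\bar\rho).
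\end{equation}

\emph{Step 3: the structure of $B$.}
Recall that $B=E_q\br{\GG/\mu}$. For $a\in\FF_p^\times$ let
\[
N_a=\{\gamma\in\GG/\mu : g\gamma=\gamma g^a\},\qquad B_a=E_q\br{N_a}\subset B .
\]
Choose a clopen set $O_a\subset N_a$ of representatives for $N_a/C$. Let $M_a=E_q\br{O_a}$, with $C$ acting through $E_q$. Then $B_a=M_a\otimes\Gamma$. Here $g$ acts on the left by $m\otimes y\mapsto gm\otimes g^ay$, and the right action is on the second factor.

The complement of $\bigcup_aN_a$ is a disjoint union of compact open sets on which $C\times C$ acts freely by left and right multiplication. So $B/\bigoplus_aB_a$ is induced from the trivial subgroup of $C\times C$. For $a\neq1$ the $C$-module $B_a^{\ad}$ is induced as well. Thus for $s\geq2$,
\begin{equation}\label{eq:decomp}
H^s(C;M)=\bigoplus_aH^s(C;M_a),\qquad H^s(C;B^{\ad})=H^s(C;M_1)\otimes\Gamma .
\end{equation}

\emph{Step 4: the remaining terms vanish.}
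By \eqref{eq:decomp} we can write $\theta_1=bx^p$, where $b=\sum_im_i\otimes g^i$ and each $m_i\in M_1$ is invariant. Both $\theta$ and $\theta_0$ have sections over $\ZZ$, so
\[
\theta_1\otimes\ZZ=x^p\sum_im_i=0\in H^{2p}(C;M).
\]
By \eqref{eq:decomp} again, $\sum_im_i$ is a norm in $M_1$. Changing $m_0$ by this norm does not change $\theta_1$. So we may assume that $\sum_i m_i=0$, which means that $b=b'(g-1)$ with $b'\in M_1^C\otimes\Gamma$.

Then $\theta_1$ is the pushforward of the Hochschild class $(g-1)x^p\in[\Gamma,\Sigma^{2p}\Gamma]$ along the bimodule map $b'\colon\Gamma\to B$. This class has a section over $\ZZ$, since $g-1$ acts on $\ZZ$ as zero. For any such section, $d(x^{p-1})$ lies in $H^{4p-3}(C;\ZZ)=0$. Hence $\theta_1$ has a section $\sigma_1$ with $d_{\sigma_1}(x^{p-1})=0$.

The Baer sum $\sigma'$ of $\sigma_0$ and $\sigma_1$ is a section of $\theta$, and $d_{\sigma'}(x^{p-1})$ is given by \eqref{eq:theta0}. We have $\sigma=\sigma'+t$ for some $t\in H^{2p-1}(C;M)$. Write $t=\sum_at_a$ as in \eqref{eq:decomp}. The functor $B_a\otimes_\Gamma-$ twists the action by $g\mapsto g^a$ and then tensors with $M_a$. So it carries $x^j$ to multiplication by $a^jx^j$. By \eqref{eq:change},
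\[
d_\sigma(x^{p-1})-d_{\sigma'}(x^{p-1})=\sum_a(a^{p-1}-1)x^{p-1}t_a=0 .
\]
This completes the proof.
\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $p=2$ was proved in Section \ref{sec:two}, so let $p$ be odd. Let $\cC$ be an enhancement, and let $k$ be a height of $\cT$ divisible by $p-1$. Multiplication by $x$ is injective on the cohomology of $C$ in positive degrees, so $x^{2p-2}\delta(v_1)\neq0$ by Lemma \ref{lem:Cp}. Proposition \ref{prop:differential} for the standard enhancement shows that $d_{2p-1}(x^{p-1})\neq0$. The same proposition for $\cC$ then gives $c_k(\alpha^{\cC})\neq0$. With Theorem \ref{thm:criterion}, this proves (1).

For (2), we have just seen that $c_{p-1}(\alpha^{\cC})\neq0$. It remains to check that $c_k(\alpha^{\cC})$ does not depend on $k$. Lift $\alpha^{\cC}$ to $\pi_q(L_nS^0/p)$. The group $\pi_q(L_1S^0/p)$ is cyclic of order $p$, generated by $\tilde\alpha$, so the image of our lift there is $b\tilde\alpha$ for some $b\in\FF_p$. For $1\leq k\leq n$ the map
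\[
\pi_*(E_k/p)\to\pi_*(L_1E_k/p)=v_1^{-1}\pi_*(E_k/p)
\]
is injective. Hence $c_k(\alpha^{\cC})=b$ for all $k$, and Theorem \ref{thm:criterion} applies.
\end{proof}

Finally, we return to the smash product and to Spanier--Whitehead duality.

\begin{corollary}
In the cases of Theorem \ref{thm:main}, every enhancement $\cC$ has a symmetric monoidal structure with unit $\Phi\one$ whose tensor product preserves colimits in each variable. For any such structure, $\cC$ is equivalent as a symmetric monoidal $\infty$-category to $\Sp_{K(n)}$, respectively $\Sp_{E(n)}$.
\end{corollary}
\begin{proof}
For existence, transport the local smash product along the equivalence $U$. Given any such structure, the functor $G\colon\Sp\to\cC$ is symmetric monoidal \cite[Corollary 4.8.2.19]{HA}. By Theorem \ref{thm:criterion}, $UG$ is the $K(n)$-localization, respectively the $E(n)$-localization. By the universal property of a symmetric monoidal localization, the equivalence induced by $G$ is symmetric monoidal.
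\end{proof}

\end{document}
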